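\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\restate}[2]{\noindent\textbf{Proposition~\ref{#1} (restatement).} {\itshape #2}\medskip}

\begin{document}

\title{No Dimension-free Maximal Inequality for Balls in Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stein's dimension-free bound for the Hardy--Littlewood maximal operator fails on flat tori, for every finite $p$ and by a power of the dimension. In geometric terms, there is an $n$-dimensional flat torus containing a set of measure at most $n^{-c}$ such that every point of the torus is the center of a ball almost entirely filled by the set. Consequently Lebesgue's density theorem fails for Haar measure on an infinite-dimensional flat torus.
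\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\Lambda$ be a lattice in $\RR^n$ (all our lattices have full rank). Let $T=\RR^n/\Lambda$ be the corresponding \emph{flat torus}, with its Riemannian distance $d(x,y)=\dist(x-y,\Lambda)$ and its Haar probability measure $|\cdot|$. Writing $B(x,r)$ for the open ball, we have the \emph{ball means} and the \emph{maximal operator}
\[
A_rf(x)=\frac1{|B(x,r)|}\int_{B(x,r)}f,\qquad M_Tf=\sup_{r>0}A_r|f| .
\]
We write $\|M_T\|_{p\to p}$ for the norm on $L_p(T)$, and $\|M_T\|_{p\to p,w}\le\|M_T\|_{p\to p}$ for the weak type norm.

Stein proved that for each $p>1$ the maximal operator of $\RR^n$ is bounded on $L_p$ independently of $n$~\cite{Stein82,SS83}. We show that this does not carry over to the simplest compact manifolds which are locally isometric to $\RR^n$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large $n$, some $n$-dimensional flat torus $T$ satisfies $\|M_T\|_{p\to p,w}\ge\frac12 n^{c/p}$ for every $1\le p<\infty$.
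\end{theorem}

In particular no dimension-free bound holds for the class of compact Lie groups with bi-invariant metrics, or for the class of Riemannian symmetric spaces. Apart from the value of $c$ the theorem is best possible. By a result of Naor and Tao~\cite{NT10}, recalled in the Appendix, every flat torus of dimension $n\ge2$ has $\|M_T\|_{p\to p}\le C_p(n\log n)^{1/p}$ for $p>1$. So the worst-case growth is $n^{\Theta(1/p)}$.

The problem of finding the geometries to which Stein's theorem extends has mostly had positive answers. Dimension-free bounds hold for every norm on $\RR^n$ when $p\ge2$~\cite{Bou86}, and for all $p>1$ in the cases of cubes~\cite{Bou14}, Heisenberg groups~\cite{Zie05}, real and complex hyperbolic spaces~\cite{Li13}, and, very recently, Euclidean balls in $\ZZ^n$~\cite{HNW26,JS26}; see~\cite{DGM18} for a survey. As Li~\cite{Li13} remarks, little is known for Riemannian manifolds. The closest negative results are the non-Riemannian spaces of~\cite{NT10} with weak type $(1,1)$ norm of order $n\log n$, the lower bound of order $(\log n)^{1/p}$ for certain ellipsoids in $\ZZ^n$~\cite{BMSW19}, and the exponential growth for Gaussian measure~\cite{CS14}, which is not translation invariant. For flat tori we know of no earlier lower bound that tends to infinity, even at $p=1$.

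It is tempting to think that a bound for $T$ can be transferred from $\RR^n$. Transference does control the Euclidean ball wrapped around $T$ \emph{with multiplicity}, and this is the ball mean as long as $r$ is below the injectivity radius. In general, however, $B(0,r)$ is the intersection of a Euclidean ball with the Voronoi cell of $\Lambda$. These intersections are symmetric convex bodies, but they are not dilates of one another, and our proof exploits the way their shape changes with $r$.

\subsection{Geometric interpretation}
A dimension-free inequality would say that if a set $E$ is small, then around most points every ball is mostly free of $E$. In our examples there is no such point at all.

\begin{theorem}\label{thm:set}
There is a constant $c>0$ such that for all sufficiently large $n$ there are an $n$-dimensional flat torus $T$ and an open set $E\subset T$ with
\[
|E|\le n^{-c}\qquad\text{and}\qquad \sup_{r>0}\frac{|E\cap B(x,r)|}{|B(x,r)|}\ge1-n^{-c}\quad\text{for every }x\in T .
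\]
\end{theorem}

Theorem~\ref{thm:main} follows by testing $M_T$ on the indicator of $E$, since $M_T1_E>\frac12$ everywhere and $\|1_E\|_p\le n^{-c/p}$.

\subsection{Maximal inequalities and differentiation on the infinite torus}
One reason to seek dimension-free bounds, going back to Stein~\cite{Stein83}, is the hope of doing analysis in infinite dimensions. For Gaussian measures on Hilbert space the density theorem can fail~\cite{Pre81} or hold~\cite{Tis88}, and the dividing line is now known~\cite{WYZZZ26}. The infinite torus $(\RR/\ZZ)^{\mathbb N}$ looks more promising, since it has an invariant measure. Differentiation there has been studied mainly for bases of rectangles; see, e.g.,~\cite{Kosz20}.

Call a metric on this group \emph{flat} if it is the quotient metric obtained by presenting the group as a Hilbert space modulo a closed subgroup. Such a metric is translation invariant.

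\begin{theorem}\label{thm:density}
There is a flat metric on $(\RR/\ZZ)^{\mathbb N}$, inducing the product topology, such that for every $\ep>0$ some open set $E$ of Haar measure less than $\ep$ satisfies
\[
\limsup_{r\to0}\frac{|E\cap B(x,r)|}{|B(x,r)|}=1\qquad\text{for every }x .
\]
\end{theorem}

Thus centered balls do not differentiate even the indicator of an open set.

\subsection{Possible refinements}
The constant $c$ which we obtain is very small, and we do not determine the optimal exponent for any $p$. Our lattices are also highly structured, and the proof says nothing about a random lattice. Finally, we rely on the freedom to glue tori along finite groups. It would be interesting to know whether gluing along centers gives the same phenomenon for compact semisimple groups.

\subsection{Proof overview}
We first pass from ball means to operators which respect products. Put $F_\Lambda(x)=\dist(x,\Lambda)^2$. For $\beta>0$ let $\mu_{\Lambda,\beta}$ be the probability measure on $T$ whose density is
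\[
p_{\Lambda,\beta}=e^{-\beta F_\Lambda}/Z_\beta,\qquad Z_\beta=\int_Te^{-\beta F_\Lambda}.
\]
We call it the \emph{Gibbs measure} at temperature $1/\beta$, and let $G_\beta f(x)=\int f(x+u)\,d\mu_{\Lambda,\beta}(u)$. Since $e^{-\beta s^2}=\int_s^\infty2\beta re^{-\beta r^2}dr$,
\begin{equation}\label{eq:mix}
G_\beta=\int_0^\infty A_r\,d\nu_\beta(r),\qquad d\nu_\beta(r)=Z_\beta^{-1}\,2\beta re^{-\beta r^2}|B(0,r)|\,dr ,
\end{equation}
and $\nu_\beta$ is a probability measure. Hence $G_\beta f\le M_Tf$ pointwise. (Pointwise comparisons between metric means and product kernels are used for upper bounds in~\cite{SS83} and, on the hypercube, in~\cite{HKS14}.)

Throughout, $K$ is an integer exceeding a suitable absolute constant, the constants implied by $O(\cdot)$ are absolute, and
\[
\beta_k=\frac{K+k}{4K}\in\Big(\frac14,\frac12\Big],\qquad 1\le k\le K .
\]
In $\RR^n$ the Gibbs measure is Gaussian, so its Fourier transform is positive and monotone in $\beta$. On a torus, we show that a single Fourier coefficient can follow any prescribed pattern of signs.

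\def\propsigns{There is an absolute constant $\kappa>0$ with the following property. For every nonempty $J\subseteq\{1,\dots,K\}$ there are a lattice $\Lambda$ of dimension $K^{O(1)}$ and a nontrivial character $\chi$ of its torus such that the real number $\int\chi\,d\mu_{\Lambda,\beta_k}$ is at most $-\kappa$ for $k\in J$ and at least $\kappa$ for $k\notin J$.}
\begin{prop}\label{prop:signs}\propsigns\end{prop}

In a product of $\log_2K$ such tori, every combination of signs can be made to occur at some $\beta_k$. Each point can therefore select a temperature at which all the characters are pushed in the same direction. This gives Theorems~\ref{thm:set} and~\ref{thm:density} (Sec.~\ref{sec:sets}).

To prove Proposition~\ref{prop:signs} we track how well the Gibbs measure detects a translation. A \emph{marked lattice} is a pair $(\Lambda,v)$ with $2v\in\Lambda$. Its \emph{affinity} is
\[
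\Aff_\beta(\Lambda,v)=\int_T\sqrt{p_{\Lambda,\beta}(x)\,p_{\Lambda,\beta}(x-v)}\,dx\in[0,1].
\]
This is near $1$ if translation by $v$ almost preserves the measure, and near $0$ if the measure and its translate are almost singular.

If the heat kernel were used in place of $p_{\Lambda,\beta}$, adding vectors to the lattice could only increase the affinity, because the new kernel would be a push-forward of the old one. The main point of the paper is that for Gibbs measures this monotonicity fails completely (Sec.~\ref{sec:refine}).

\def\proprefine{There are an integer $Q$ with $K\le Q\le K^{O(1)}$, a marked lattice $(\Gamma,v)$ of dimension at most $Q$ with $\max F_\Gamma\le Q$, and a lattice $\Gamma'\supseteq\Gamma$ of index at most $2^Q$, such that for all $k$,
\[
\Aff_{\beta_k}(\Gamma,v)\ge1-K^{-3}\qquad\text{and}\qquad\Aff_{\beta_k}(\Gamma',v)\le K^{-3}.
\]}
\begin{prop}\label{prop:refine}\proprefine\end{prop}

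The second step (Sec.~\ref{sec:switch}) builds one lattice which behaves like $\Gamma$ below a given temperature and like $\Gamma'$ above it. It rests on a sharp threshold for Voronoi cells, proved in Sec.~\ref{sec:voronoi}.

\def\propswitch{Let $Q\ge K$ and $0\le j\le K$ be integers. Let $(\Gamma,v)$ be a marked lattice in $\RR^d$, and let $\Gamma'\supseteq\Gamma$ have index at most $2^Q$ and satisfy $F_\Gamma\le F_{\Gamma'}+Q$. Then there is a marked lattice $(\Lambda,\bar v)$ of dimension $d+Q^{O(1)}$ such that $\Aff_{\beta_k}(\Lambda,\bar v)$ is within $K^{-3}$ of $\Aff_{\beta_k}(\Gamma,v)$ for $k>j$, and within $K^{-3}$ of $\Aff_{\beta_k}(\Gamma',v)$ for $k\le j$. Moreover $|F_\Lambda(y)-F_\Lambda(y-\bar v)|\le\max F_\Gamma$ for all $y$.}
\begin{prop}\label{prop:switch}\propswitch\end{prop}

In Sec.~\ref{sec:signs} we apply this twice to make the affinity drop at exactly one $\beta_k$, take orthogonal sums, and convert the affinity into a Fourier coefficient. The classical results which we quote are collected in the Appendix.

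\begin{remark}
The $\beta_k$ have to be closely spaced, because $\sup_{\beta\in2^{\ZZ}}|G_\beta f|$ obeys an $L_2$ bound uniformly over all flat tori. Indeed, let $u$ have law $\mu_{\Lambda,\beta}$, represented on the Voronoi cell. By the Brascamp--Lieb inequality $\EE\langle u,e\rangle^2\le1/(2\beta)$ for unit vectors $e$. Also $p_{\Lambda,\beta}$ is Lipschitz on $T$, with gradient $-2\beta u\,p_{\Lambda,\beta}$. So the Fourier coefficients satisfy
\[
|1-\hat\mu_{\Lambda,\beta}(\xi)|\le\pi^2|\xi|^2/\beta,\qquad|\hat\mu_{\Lambda,\beta}(\xi)|\le\sqrt{2\beta}/(2\pi|\xi|).
\]
Hence $\sum_{\beta\in2^\ZZ}|\hat\mu_{\Lambda,\beta}(\xi)-e^{-|\xi|^2/\beta}|^2=O(1)$. The bound follows from Parseval's identity and Stein's maximal theorem for the heat semigroup.
\end{remark}

\section{Gibbs measures and Voronoi cells}\label{sec:voronoi}
For a lattice $S\subset\RR^m$, a point $w\in\RR^m$ and $z\in S$, define the \emph{cost}
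\[
c_w(z)=|w-z|^2-|w|^2=|z|^2-2\langle w,z\rangle .
\]
The Voronoi cell $V_S=\{w:c_w(z)\ge0\text{ for all }z\in S\}$ is a symmetric convex fundamental domain on which $F_S(w)=|w|^2$. Let $\gamma_\beta$ be the Gaussian measure on $\RR^m$ with density proportional to $e^{-\beta|w|^2}$. We begin with some elementary facts.

\begin{lemma}\label{lem:facts}~
\begin{enumerate}
\item\label{f1} \emph{Products:} For orthogonal sums, $\mu_{\Lambda\oplus\Lambda',\beta}=\mu_{\Lambda,\beta}\otimes\mu_{\Lambda',\beta}$, and
\[
\Aff_\beta(\Lambda\oplus\Lambda',(v,v'))=\Aff_\beta(\Lambda,v)\Aff_\beta(\Lambda',v').
\]
\item\label{f2} \emph{Conditioning:} Represented on $V_S$, the measure $\mu_{S,\beta}$ is $\gamma_\beta$ conditioned on $V_S$. For all $t$, $\mu_{S,\beta}(|w|>t)\le\gamma_\beta(|w|>t)$.
\item\label{f3} \emph{Square roots:} For probability densities $p,p'$,
\[
\|\sqrt p-\sqrt{p'}\|_2^2\le\|p-p'\|_1\le2\|\sqrt p-\sqrt{p'}\|_2 .
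\]
\end{enumerate}
\end{lemma}

The first holds because squared distances add. For the second, note that along each ray from the origin, conditioning on $V_S$ conditions $|w|$ to lie in an initial interval. The third follows from $|p-p'|=|\sqrt p-\sqrt{p'}|(\sqrt p+\sqrt{p'})$ and Cauchy--Schwarz.

We need a lattice for which a small change of temperature turns a clear nearest lattice point into an occasional near tie. The first half of the next lemma is the standard argument that lattices achieve capacity on the Gaussian channel, due to Poltyrev~\cite{Pol94} (see also~\cite{Loe97}). Recall that a lattice vector is \emph{primitive} if it belongs to a basis. Every nonzero lattice vector is a positive integer multiple of a primitive one.

\begin{lemma}\label{lem:threshold}
Let $R\ge K$ and $0\le j\le K$ be integers. There is a lattice $S$ of dimension $m=R^4$ such that a random point $w\in V_S$ with law $\mu_{S,\beta_k}$ has the following properties.
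\begin{enumerate}
\item If $k>j$, then with probability at least $1-e^{-R}$ every nonzero $z\in S$ has $c_w(z)\ge R$.
\item If $k\le j$, then with probability at least $R^{-6}$ some primitive $z\in S$ has $c_w(z)\le1/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
b=\frac{K+j+1/2}{4K},\qquad\theta=\frac1{8K}\ge\frac1{8R},\qquad b^+=(1+\theta)b,\qquad\rho^2=\frac m{2b}.
\]
Then $b^+\le1$. Moreover $\beta_k\ge b^+$ for $k>j$, and $\beta_k\le(1-\theta)b$ for $k\le j$. Let $B_\rho$ be the centered Euclidean ball of radius $\rho$, and let
\[
h(z)=\gamma_{b^+}\{w\in B_\rho:|w-z|^2\le(1-\theta/6)\rho^2\}.
\]
By Fubini's theorem $\int h\le(1-\theta/6)^{m/2}\vol B_\rho$. Theorem~\ref{thm:siegel} gives a lattice $S$ of covolume $\vol B_\rho$ with
\begin{equation}\label{eq:siegel}
\sum_{z\in S\setminus\{0\}}h(z)\le(1-\theta/6)^{m/2}.
\end{equation}
Write $V=V_S$, and let $W\subseteq V$ be the set of $w$ such that $c_w(z)\ge R$ for all nonzero $z\in S$.

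\textbf{Case I: $k>j$.}

We have $\theta\rho^2/6\ge R^3/96\ge R$. So if $w\notin W$ and $|w|^2\le(1-\theta/3)\rho^2$, then $|w-z|^2\le(1-\theta/6)\rho^2$ for some nonzero $z\in S$. If instead $|w|^2>(1-\theta/3)\rho^2$, then
\[
2b^+|w|^2/m>(1+\theta)(1-\theta/3)\ge1+\theta/3 .
\]
By \eqref{eq:siegel} and the tail bound \eqref{eq:chi} of the Appendix,
\[
\gamma_{b^+}(\RR^m\setminus W)\le(1-\theta/6)^{m/2}+2e^{-m\theta^2/72}\le e^{-R}.
\]
The set $W$ is symmetric and convex, so $\gamma_\beta(W)$ is nondecreasing in $\beta$. Thus
\begin{equation}\label{eq:W}
\gamma_\beta(W)\ge1-e^{-R}\qquad\text{for all }\beta\ge b^+ .
\end{equation}
Conditioning on $V\supseteq W$ only increases this probability.

\textbf{Case II: $k\le j$.}

Let $\beta=\beta_k$. Among sets of a given volume the centered ball has the largest Gaussian measure, so by \eqref{eq:chi}
\[
\gamma_\beta(V)\le\gamma_\beta(B_\rho)\le2e^{-m\theta^2/8}\le\tfrac12 .
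\]
On the other hand $4\beta\ge1\ge b^+$, so \eqref{eq:W} gives $\gamma_\beta(2V)=\gamma_{4\beta}(V)\ge\frac34$. The function $t\mapsto\log\gamma_\beta(tV)$ is concave. Its slope on $[1-s,1]$ is therefore at least its slope on $[1,2]$, and for $0<s<1$
\[
\mu_{S,\beta}\big(V\setminus(1-s)V\big)\ge1-(2/3)^s\ge s/4 .
\]
Take $s=1/(64R^5)$. By Lemma~\ref{lem:facts}.\ref{f2} and \eqref{eq:chi}, $\mu_{S,\beta}(|w|^2>4m)\le2e^{-m/8}\le s/8$. So with probability at least $s/8\ge R^{-6}$ we have both $w\notin(1-s)V$ and $|w|^2\le4m$.

For such a $w$, some nonzero $z\in S$ satisfies $2\langle w,z\rangle>(1-s)|z|^2$. This inequality persists when $z$ is divided by a positive integer, so we may take $z$ primitive. It implies $|z|\le4|w|$, and hence
\[
c_w(z)<s|z|^2\le64sm=1/R .\qedhere
\]
\end{proof}

\section{A finer lattice can see more: proof of Proposition~\ref{prop:refine}}\label{sec:refine}
\restate{prop:refine}{\proprefine}

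Let $q$ be a power of $4$ with $K^7\le q<4K^7$. Let $H$ be a $q\times q$ Hadamard matrix, so that $H$ has entries $\pm1$ and $H^{\mathsf T}H=qI$. Consider the lattices
\[
D=\Big\{x\in\ZZ^q:\sum x_i\text{ is even}\Big\},\qquad D'=\{x\in\RR^q:H^{\mathsf T}x\in2\ZZ^q\}=\tfrac2qH\ZZ^q,
\]
both marked by $e_1$. For integral $x$, every entry of $H^{\mathsf T}x$ has the parity of $\sum x_i$. Hence $D\subseteq D'$. The lattice $D'$ is cubic, with side $2/\sqrt q$, so the index is $2(\sqrt q/2)^q\le q^q$. Since $H^{\mathsf T}e_1$ has entries $\pm1$, the point $e_1$ is the center of a cube of $D'$.

For $L\in\{D,D'\}$ put $\Delta_L(x)=F_L(x-e_1)-F_L(x)$.

\begin{claim}\label{cl:delta}
We have $F_{D'}\le F_D\le q$. With respect to Haar measure,
\[
\EE\Delta_D^2=\frac2{(q+1)(q+2)}\qquad\text{and}\qquad\EE\Delta_{D'}^2=\frac1{3q}.
\]
\end{claim}

\begin{proof}
The functions $|\Delta_D|$ and $\max\{F_D(x),F_D(x-e_1)\}$ are $\ZZ^q$-periodic, so consider $x\in[-\frac12,\frac12]^q$. The nearest integer point is $0\in D$. A nearest point with odd sum is obtained by rounding one coordinate the other way, which for coordinate $i$ adds $1-2|x_i|$ to the squared distance. (This is the decoding rule of~\cite[Ch.~20]{CS99}.) So $\Delta_D(x)=\min_i(1-2|x_i|)$, the minimum of $q$ independent uniform variables on $[0,1]$. This gives the first formula, and also $F_D\le q/4+1\le q$.

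For $D'$, use coordinates $y\in[-\frac12,\frac12]^q$ with respect to its orthogonal basis. Then
\[
\Delta_{D'}=\frac4q\sum_{i=1}^q\Big(\big(\tfrac12-|y_i|\big)^2-y_i^2\Big)=\frac4q\sum_{i=1}^q\big(\tfrac14-|y_i|\big).
\]
The summands are independent, with mean $0$ and variance $1/48$.
\end{proof}

It remains to amplify the gap between these two second moments. Rescaling a marked lattice by $q^{-1/2}$ has the same effect on its affinity as replacing $\beta$ by $\lambda=\beta/q$. By the definition of affinity,
\[
1-\Aff_\lambda(L,e_1)=\frac12\int\big(1-e^{-\lambda\Delta_L/2}\big)^2p_{L,\lambda}.
\]
For $\beta\in[\frac14,\frac12]$ we have $0\le\lambda F_L\le1$. Hence $e^{-1}\le p_{L,\lambda}\le e$ and $|\lambda\Delta_L|\le1$, and the right side is within absolute constant factors of $\lambda^2\EE\Delta_L^2$. By Claim~\ref{cl:delta} there are absolute constants $C_1,c_1>0$ with
\[
\Aff_\lambda(D,e_1)\ge1-C_1q^{-4},\qquad\Aff_\lambda(D',e_1)\le1-c_1q^{-3}.
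\]

Let $\Gamma$ and $\Gamma'$ be the orthogonal sums of $q^{7/2}$ copies of $q^{-1/2}D$ and of $q^{-1/2}D'$ respectively, and let $v=q^{-1/2}(e_1,\dots,e_1)$. By Lemma~\ref{lem:facts}.\ref{f1},
\[
\Aff_\beta(\Gamma,v)\ge1-C_1q^{-1/2}\ge1-K^{-3},\qquad\Aff_\beta(\Gamma',v)\le e^{-c_1\sqrt q}\le K^{-3}.
\]
The dimension is $q^{9/2}$, we have $\max F_\Gamma\le q^{7/2}$, and $\log_2[\Gamma':\Gamma]\le q^{9/2}\log_2q$. So $Q=q^5$ has the required properties.\qed

\section{Temperature as a switch: proof of Proposition~\ref{prop:switch}}\label{sec:switch}
\restate{prop:switch}{\propswitch}

We attach an auxiliary lattice $S$ in such a way that moving to another coset of $\Gamma$ in $\Gamma'$ requires moving to another point of $S$. At low temperature this is prohibitively expensive. At high temperature there are so many near ties that it is almost free.

\subsection{Choosing the glue}
Let $R=Q^{10}$, and let $S$ be the orthogonal sum of $R^8$ copies of the lattice of Lemma~\ref{lem:threshold}. We call these copies \emph{blocks}. The dimension of $S$ is $R^{12}$, and $V_S$ is the product of the cells of the blocks. For $w\in V_S$ the cost $c_w(z)$ is a sum of nonnegative contributions from the blocks. Under $\mu_{S,\beta}$ the components of $w$ in the blocks are independent.

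\begin{lemma}\label{lem:glue}
There is a homomorphism $\phi:S\to\Gamma'/\Gamma$ such that, for each $k$, the following holds for all $w\in V_S$ outside a set of $\mu_{S,\beta_k}$-measure at most $e^{-Q^2}$.
\begin{enumerate}
\item If $k>j$, then $c_w(z)\ge Q$ for all nonzero $z\in S$.
\item If $k\le j$, then every element of $\Gamma'/\Gamma$ equals $\phi(z)$ for some $z\in S$ with $c_w(z)\le Q^{-7}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement does not involve $\phi$. By a union bound over the blocks it fails with probability at most $R^8e^{-R}\le e^{-Q^2}$.

For the second we use the subset-sum argument of Erd\H os and R\'enyi~\cite{ER65}. Choose $\phi$ uniformly at random among all homomorphisms, independently of $w$. Let $\ell=Q^3$. The expected number of blocks containing a primitive vector of cost at most $1/R$ is at least $R^2$. By the Chernoff bound, except with probability $e^{-R^2/8}$, we can find such vectors $z_1,\dots,z_\ell$ in distinct blocks. Fix a $w$ for which this happens. Every subset sum of the $z_i$ then has cost at most $\ell/R=Q^{-7}$.

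The $z_i$ are part of a basis of $S$, so the $\phi(z_i)$ are independent and uniform in $\Gamma'/\Gamma$. Their $2^\ell-1$ nonempty subset sums are uniform. They are also pairwise independent, since of two distinct subsets one contains an index missing from the other. By Chebyshev's inequality, a given element of $\Gamma'/\Gamma$ is missed by all of them with probability at most $2^Q/(2^\ell-1)$.

Take a union bound over $\Gamma'/\Gamma$ and sum over $k\le j$. The expectation over $\phi$ of the total measure of the exceptional sets is at most
\[
K\Big(e^{-R^2/8}+\frac{4^Q}{2^{Q^3}-1}\Big)\le e^{-Q^2}.
\]
Some $\phi$ does at least as well as the average.
\end{proof}

\subsection{Comparing the Gibbs measures}
We now glue, in the sense of~\cite[Ch.~4]{CS99}. Let
\[
\Lambda=\{(x,z)\in\Gamma'\oplus S:\ x+\Gamma=\phi(z)\},\qquad\bar v=(v,0).
\]
This is a lattice, since it has finite index in $\Gamma'\oplus S$. It projects onto $S$ with kernel $\Gamma\times\{0\}$. Hence $2\bar v\in\Lambda$, and up to a null set the torus of $\Lambda$ is identified with $X=(\RR^d/\Gamma)\times V_S$. Translation by $\bar v$ acts on the first factor only. For $(x,w)\in X$,
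\[
F_\Lambda(x,w)=|w|^2+U(x,w),\qquad U(x,w)=\min_{z\in S}\big[F_\Gamma(x-\phi(z))+c_w(z)\big].
\]
Costs are nonnegative, $z=0$ is allowed, and $F_{\Gamma'}(x)=\min_{g\in\Gamma'/\Gamma}F_\Gamma(x-g)$. Therefore
\begin{equation}\label{eq:sandwich}
0\le F_{\Gamma'}(x)\le U(x,w)\le F_\Gamma(x).
\end{equation}
This proves the last assertion of the proposition.

Fix $k$ and put $\beta=\beta_k$. Let $L=\Gamma$ if $k>j$, and $L=\Gamma'$ if $k\le j$. By \eqref{eq:sandwich} and the hypothesis, $|U-F_L|\le Q$ everywhere. Now suppose $w$ is outside the exceptional set of Lemma~\ref{lem:glue}. If $k>j$, each term with $z\ne0$ in the minimum is at least $F_{\Gamma'}(x)+Q\ge F_\Gamma(x)$, so $U=F_L$. If $k\le j$, then $F_L\le U\le F_L+Q^{-7}$.

Let $p$ be the density of $\mu_{\Lambda,\beta}$ on $X$. Let $p'$ be the probability density on $X$ proportional to $e^{-\beta F_L(x)}e^{-\beta|w|^2}$, under which $w$ has law $\mu_{S,\beta}$. Then $p$ is proportional to $e^{-\beta(U-F_L)}p'$, and
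\[
\int_X\big|e^{-\beta(U-F_L)}-1\big|\,p'\le Q^{-7}+e^{Q}e^{-Q^2}\le2Q^{-7}.
\]
Normalizing at most doubles this error, so $\|p-p'\|_1\le4Q^{-7}$. By Lemma~\ref{lem:facts}.\ref{f3}, $\|\sqrt p-\sqrt{p'}\|_2\le2Q^{-7/2}$.

Let $\tau$ denote translation by $\bar v$, a unitary operator on $L_2(X)$. By definition $\langle\sqrt p,\tau\sqrt p\rangle=\Aff_\beta(\Lambda,\bar v)$. Since $p'$ is a product whose first factor is the lift of $p_{L,\beta}$ to $\RR^d/\Gamma$, we also have $\langle\sqrt{p'},\tau\sqrt{p'}\rangle=\Aff_\beta(L,v)$. Consequently
\[
|\Aff_\beta(\Lambda,\bar v)-\Aff_\beta(L,v)|\le2\|\sqrt p-\sqrt{p'}\|_2\le4Q^{-7/2}\le K^{-3},
\]
as required.\qed

\section{Prescribing signs: proof of Proposition~\ref{prop:signs}}\label{sec:signs}
\restate{prop:signs}{\propsigns}

The proof has two parts.

\begin{lemma}\label{lem:pattern}
For every nonempty $J\subseteq\{1,\dots,K\}$ there is a marked lattice of dimension $K^{O(1)}$ whose affinity at $\beta_k$ is at most $3K^{-2}$ for $k\in J$ and at least $1-3K^{-2}$ for $k\notin J$.
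\end{lemma}

\begin{lemma}\label{lem:convert}
There are absolute constants $\kappa,\delta>0$ with the following property. Given a marked lattice $(L,v)$ in $\RR^d$, let
\[
\Lambda=\{(t,x):t\in\ZZ,\ x\in tv+L\}\subset\RR\times\RR^d,\qquad\chi(t,x)=e^{2\pi it}.
\]
For $\beta\in[\frac14,\frac12]$, the number $\int\chi\,d\mu_{\Lambda,\beta}$ is real. It is at least $\kappa$ if $\Aff_\beta(L,v)\ge1-\delta$, and at most $-\kappa$ if $\Aff_\beta(L,v)\le\delta$.
\end{lemma}

Together these give the proposition as soon as $3K^{-2}\le\delta$.

\begin{proof}[Proof of Lemma~\ref{lem:pattern}]
Fix $j\in J$. Apply Proposition~\ref{prop:switch}, with this $j$, to the lattices of Proposition~\ref{prop:refine}. We obtain a marked lattice $(L_1,v_1)$ whose affinity is at least $1-2K^{-3}$ for $k>j$ and at most $2K^{-3}$ for $k\le j$. It also satisfies $|F_{L_1}(y)-F_{L_1}(y-v_1)|\le Q$.

Let $L_1'=L_1+\ZZ v_1$, which contains $L_1$ with index at most $2$. Since
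\[
F_{L_1'}(y)=\min\{F_{L_1}(y),F_{L_1}(y-v_1)\},
\]
we have $F_{L_1}\le F_{L_1'}+Q$. Since $v_1\in L_1'$, the affinity of $(L_1',v_1)$ is identically $1$. Apply Proposition~\ref{prop:switch} again, to $L_1\subseteq L_1'$ and with $j-1$ in place of $j$. The resulting marked lattice has dimension $K^{O(1)}$. Its affinity is at most $3K^{-3}$ for $k=j$, and at least $1-3K^{-3}$ for all $k\ne j$.

Now take the orthogonal sum of these marked lattices over $j\in J$, and use Lemma~\ref{lem:facts}.\ref{f1}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Clearly $\chi$ is a nontrivial character of the torus of $\Lambda$. Up to a null set, identify this torus with $[-\frac12,\frac12]\times\RR^d/L$. Separating the even and odd layers of $\Lambda$ and using $2v\in L$, we get
\[
F_\Lambda(t,x)=\min\big\{t^2+F_L(x),\ (1-|t|)^2+F_L(x-v)\big\}.
\]
Write $a(t)=e^{-\beta t^2}$, $p=p_{L,\beta}$ and $p_v=p(\cdot-v)$. The marginal density of $t$ is even, and on $[0,\frac12]$ it is proportional to
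\[
h(t)=\int_{\RR^d/L}\max\{a(t)p,\ a(1-t)p_v\},\qquad 0<h\le2 .
\]
Therefore
\begin{equation}\label{eq:coef}
\int\chi\,d\mu_{\Lambda,\beta}=\frac{\int_0^{1/2}h(t)\cos2\pi t\,dt}{\int_0^{1/2}h(t)\,dt},
\end{equation}
and the denominator lies in $(0,1]$.

Let $\alpha=\Aff_\beta(L,v)$. On $[0,\frac12]$ we have $a(1-t)\le a(t)\le1$. Using Lemma~\ref{lem:facts}.\ref{f3}, we obtain two approximations to $h$:
\begin{align}
0\le h(t)-a(t)&\le\|p-p_v\|_1\le2\sqrt{2(1-\alpha)},\label{eq:near1}\\
0\le a(t)+a(1-t)-h(t)&\le\int\min\{p,p_v\}\le\alpha.\label{eq:near0}
\end{align}
The function $a(t)$ is strictly decreasing on $[0,\frac12]$. Because $\beta\le\frac12$, it is also strictly concave on $[0,1]$, so $a(t)+a(1-t)$ is strictly increasing on $[0,\frac12]$. Pairing $t$ with $\frac12-t$ shows that
\[
\int_0^{1/2}a(t)\cos2\pi t\,dt>0>\int_0^{1/2}\big(a(t)+a(1-t)\big)\cos2\pi t\,dt .
\]
By compactness there is a $\kappa>0$ such that both integrals have absolute value at least $2\kappa$ for all $\beta\in[\frac14,\frac12]$. Choose $\delta>0$ with $\max\{\delta,2\sqrt{2\delta}\}\le\kappa$. The lemma now follows from \eqref{eq:coef}, \eqref{eq:near1} and \eqref{eq:near0}.
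\end{proof}

\section{From signs to sets: proofs of Theorems~\ref{thm:set} and~\ref{thm:density}}\label{sec:sets}
By \eqref{eq:mix}, Theorem~\ref{thm:set} is a consequence of the following statement.

\begin{claim}\label{cl:set}
There is a $c>0$ such that for all sufficiently large $n$ there are an $n$-dimensional flat torus $T$ and an open set $E\subset T$ with $|E|\le n^{-c}$ and the following property. For every $x\in T$, some $\beta\in[\frac14,\frac12]$ satisfies $G_\beta1_E(x)\ge1-n^{-c}$.
\end{claim}

\begin{proof}
Let $K=2^N$, and list the elements of $\{-1,1\}^N$ as $\sigma(1),\dots,\sigma(K)$. For $1\le i\le N$ apply Proposition~\ref{prop:signs} with $J=\{k:\sigma_i(k)=-1\}$. This gives lattices $\Lambda_i$ and nontrivial characters $\chi_i$ such that the real numbers $m_i(k)=\int\chi_i\,d\mu_{\Lambda_i,\beta_k}$ satisfy
\begin{equation}\label{eq:signs}
\sigma_i(k)\,m_i(k)\ge\kappa\qquad\text{for all }i,k .
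\end{equation}
The dimensions of the $\Lambda_i$ sum to at most $2^{CN}$ for an absolute constant $C$. Given a large $n$, take $N=\lfloor C^{-1}\log_2n\rfloor$. Let $T$ be the Riemannian product of the $N$ tori and enough circles to make the dimension exactly $n$. Regard the $\chi_i$ as functions on $T$, and put
\[
Y=\frac1N\sum_{i=1}^N\chi_i,\qquad E=\{x\in T:|Y(x)|>\kappa/4\}.
\]
Under Haar measure the $\chi_i$ are independent with mean zero. Hoeffding's inequality, applied to $\pm\re Y$ and $\pm\im Y$, gives $|E|\le4e^{-\kappa^2N/64}$.

Now fix any $x\in T$. Since $|\re\chi_i(x)|+|\im\chi_i(x)|\ge1$, at least one of $\sum_i|\re\chi_i(x)|$ and $\sum_i|\im\chi_i(x)|$ is $N/2$ or more. Suppose it is the first; the other case is identical. Choose $k$ so that $\sigma_i(k)\re\chi_i(x)=|\re\chi_i(x)|$ for every $i$, and let $u$ be distributed according to the Gibbs measure of $T$ at $\beta_k$. By Lemma~\ref{lem:facts}.\ref{f1} the variables $\chi_i(x+u)$ are independent, with means $m_i(k)\chi_i(x)$. By \eqref{eq:signs},
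\[
\EE\re Y(x+u)=\frac1N\sum_{i=1}^Nm_i(k)\re\chi_i(x)\ge\frac\kappa2 .
\]
Hoeffding's inequality now gives
\[
G_{\beta_k}1_E(x)\ge\Pr[\re Y(x+u)>\kappa/4]\ge1-e^{-\kappa^2N/32}.
\]
Since $N\ge C^{-1}\log_2n-1$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
For $j\ge1$ let $T_j$ and $E_j$ be given by Claim~\ref{cl:set}, in a dimension $n_j$ with $n_j^{-c}\le2^{-j}$. Let $d_j$ be the metric of $T_j$, and put $s_j=2^{-j}/(1+\operatorname{diam}T_j)$. Equip $T=\prod_jT_j$ with the metric
\[
d(x,y)^2=\sum_js_j^2\,d_j(x_j,y_j)^2 .
\]
This metric induces the product topology, and $T$ is isomorphic to $(\RR/\ZZ)^{\mathbb N}$ as a topological group. The rescaled diameters are square summable, so the Hilbert direct sum of the rescaled universal covers maps onto $T$, and $d$ is the quotient metric. Thus $d$ is flat. Define $G_\beta$ on $T$ using the density proportional to $e^{-\beta d(0,\cdot)^2}$. Formula \eqref{eq:mix} remains valid.

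Let $E$ be the set of $x$ such that $x_j\in E_j$ for some $j\ge j_0$. It is open, and $|E|\le2^{1-j_0}<\ep$ for large $j_0$.

Fix $x\in T$. The Gibbs density on $T$ is a function of the $j$th coordinate times a function of the others. So the $j$th marginal of the Gibbs measure at $\beta/s_j^2$ is the Gibbs measure of $T_j$ at $\beta$. By Claim~\ref{cl:set} there are $\lambda_j\ge1/(4s_j^2)$, tending to infinity, with $G_{\lambda_j}1_E(x)\ge1-2^{-j}$ for $j\ge j_0$. For any $r_0>0$,
\[
\nu_\lambda([r_0,\infty))\le\frac{e^{-\lambda r_0^2}}{Z_\lambda}\le\frac{e^{-\lambda r_0^2}}{e^{-\lambda r_0^2/4}\,|B(0,r_0/2)|}\longrightarrow0\qquad(\lambda\to\infty).
\]
By \eqref{eq:mix} it follows that $\sup_{r<r_0}A_r1_E(x)=1$ for every $r_0>0$.
\end{proof}

\appendix
\section{Quoted results}
The lattice in Lemma~\ref{lem:threshold} comes from the Minkowski--Hlawka theorem, in the form given by Siegel's mean value formula~\cite{Sie45}.

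\begin{theorem}\label{thm:siegel}
Let $m\ge2$ and $a>0$, and let $h\ge0$ be continuous and compactly supported on $\RR^m$. Then some lattice $S\subset\RR^m$ of covolume $a$ satisfies $\sum_{z\in S\setminus\{0\}}h(z)\le a^{-1}\int h$.
\end{theorem}

We use three standard tail bounds. The first is the chi-square bound: on $\RR^m$, for $0<s\le1$,
\begin{equation}\label{eq:chi}
\gamma_\beta\Big\{w:\Big|\frac{2\beta|w|^2}m-1\Big|\ge s\Big\}\le2e^{-ms^2/8}.
\end{equation}
The Chernoff bound says that a binomial variable with mean $a$ is below $a/2$ with probability at most $e^{-a/8}$. Hoeffding's inequality says that an average of $N$ independent variables with values in $[-1,1]$ exceeds its mean by $s$ or more with probability at most $e^{-Ns^2/2}$.

Let $V$ be a symmetric convex body. The concavity of $t\mapsto\log\gamma_\beta(tV)$ on $(0,\infty)$ is a case of Pr\'ekopa's theorem~\cite{Pre73}. In the Remark of Sec.~\ref{sec:intro}, and only there, we used two further facts. Conditioning $\gamma_\beta$ on $V$ does not increase the variance of any linear functional~\cite{BL76}. The maximal operator of a symmetric diffusion semigroup is bounded on $L_2$ by an absolute constant~\cite[Ch.~III]{Stein70}.

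The upper bound stated after Theorem~\ref{thm:main} uses the following special case of~\cite{NT10}.

\begin{theorem}
Let $n\ge2$. Suppose that in a separable metric measure space every ball of radius $r$ has the same measure $b(r)\in(0,\infty)$, and that $b((1+1/n)r)\le e\,b(r)$ for all $r>0$. Then the centered maximal operator has weak type $(1,1)$ norm $O(n\log n)$.
\end{theorem}

In a flat torus $b(r)$ is proportional to $\vol(B_r\cap V_\Lambda)$. For $t\ge1$ we have $B_{tr}\cap V_\Lambda\subseteq t(B_r\cap V_\Lambda)$, so $b(tr)\le t^nb(r)$ and the theorem applies. Marcinkiewicz interpolation with the trivial $L_\infty$ bound gives $\|M_T\|_{p\to p}\le C_p(n\log n)^{1/p}$ for $p>1$.

\end{document}
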